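\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,url}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb P}
\newcommand{\cD}{\overline{\Delta}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\jet}{\operatorname{jet}}

\begin{document}
\title[The Oka property of rationally connected manifolds]{The Oka property of rationally connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected complex projective manifold of dimension $n$.
We prove that $X$ is an Oka manifold.
In particular, there is a surjective holomorphic map $\C^n\to X$.
This applies to all Fano manifolds and extends results that had been obtained for certain classes of unirational varieties.
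\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold.
It is called Oka if, for every compact convex set $K\subset \C^m$, every holomorphic map from a neighbourhood of $K$ to $X$ is a uniform limit on $K$ of holomorphic maps $\C^m\to X$.
By a theorem of Forstneri\v{c} \cite{For06}, this is equivalent to the Oka principle with approximation for maps from Stein manifolds to $X$.

Gromov \cite{Gro} proved that elliptic manifolds are Oka.
Algebraic ellipticity has since been established for smooth projective retract rational varieties \cite{Ban,Kal}, for smooth cubic hypersurfaces of dimension at least two \cite{KZ}, and for further Fano manifolds such as quartic double solids \cite{DKZ}.
Outside the rationally connected range, the recent preprint \cite{K3} shows that all K3 surfaces are Oka.

An algebraically elliptic variety is unirational, and it is expected that many rationally connected varieties are not.
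For arbitrary rationally connected manifolds there are results on maps from Riemann surfaces: Gournay's Runge theorem \cite{Gou} (see also \cite{AF}), and the existence of dense entire curves, due to Campana and Winkelmann \cite{CW}.
This leaves the question whether such manifolds are Oka, or at least dominable by $\C^n$, cf.\ \cite{CW}.
We show that they are.

\begin{theorem}\label{thm:main}
Every rationally connected complex projective manifold is an Oka manifold.
\end{theorem}

The theorem covers all Fano manifolds, by \cite{Cam,KMM}, and hence all smooth hypersurfaces of degree $d\leq n+1$ in $\CP^{n+1}$.
Together with \cite[Theorem 1.1]{For17b}, it gives a holomorphic substitute for unirationality.

\begin{corollary}
For every rationally connected complex projective manifold $X$ of dimension $n$ there is a surjective holomorphic map $\C^n\to X$.
\end{corollary}

Projectivity enters the proof only through the existence of very free rational curves, and we will in fact prove the following.

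\begin{theorem}\label{thm:general}
Let $X$ be a connected complex manifold such that every point of $X$ lies on a very free rational curve.
Then $X$ is an Oka manifold.
\end{theorem}

To enlarge the domain of a holomorphic map, we cut the map off smoothly and cancel the resulting $\dbar$-error by inserting many small rational curves.
In one variable this is the idea of \cite{Gou}, which goes back to Donaldson \cite{Don}; we do not use the results of these papers.
In $m$ variables the curves have to be inserted along hyperplanes, and so one needs holomorphic families of very free curves over convex sets of dimension $m-1$.
The main point is that such families can be constructed by induction.
Indeed, the insertion produces maps $G(z_1,z')$ which are defined for all $z_1\in \CP^1$, and then $\tau\mapsto G(z_1+\tau,z')$ is a family of rational curves with $m$ parameters.

\subsection{Notation}\label{subsec:notation}
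Throughout, $X$ is a connected complex manifold of dimension $n$, equipped with a complete Riemannian metric.
We write $\cD_r\subset \C$ for the closed disc of radius $r$ about $0$.
A map is holomorphic near a set if it is defined and holomorphic on an open neighbourhood of that set.

A holomorphic map $\gamma:\CP^1\to X$ is very free if $\gamma^\ast T_X\simeq \bigoplus \mathcal O(d_i)$ with all $d_i\geq 1$.
Equivalently, the map
\begin{equation}\label{eq:jet}
H^0(\CP^1,\gamma^\ast T_X)\longrightarrow \gamma^\ast T_X\otimes \mathcal O_{\CP^1,0}/\mathfrak m_0^2
\end{equation}
is surjective.
Let $M$ be the space of very free maps.
As $H^1(\CP^1,\gamma^\ast T_X)=0$ for $\gamma\in M$, this is a complex manifold with tangent spaces $H^0(\CP^1,\gamma^\ast T_X)$, and a holomorphic map $U\to M$ is the same as a holomorphic map $U\times \CP^1\to X$ which is very free on each $\{u\}\times\CP^1$, see \cite{Kod,Dou}.
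We use the maps
$$
\ev:M\longrightarrow X,\ \ \gamma\longmapsto \gamma(0)\qquad\text{and}\qquad \jet:M\longrightarrow T_X,\ \ \gamma\longmapsto (\gamma(0),\gamma'(0)).
$$
The differential of $\jet$ is (\ref{eq:jet}), and so $\jet$ is a submersion.

We call a compact convex subset $K$ of a complex affine space \emph{liftable} if every map $f$ to $X$ which is holomorphic near $K$ can be written near $K$ as $\ev\circ g$, with $g$ a holomorphic map to $M$.
A \emph{polyhedron of type $(m,e)$}, where $m,e\geq 0$, is a non-empty compact set of the form
$$
\{z\in \C^m\mid |\ell_i(z)|\leq 1 \text{ for } i=1,\dots ,m+e\},
$$
where the $\ell_i$ are (possibly constant) complex affine functions.
By compactness, $m$ of the $\ell_i$ form a system of affine coordinates, and we always take these to be $\ell_1,\dots,\ell_m$.
Thus a polyhedron of type $(m,0)$ is a polydisc.

\section{Four lemmas}

The first lemma collects standard facts, cf.\ \cite[Chapter 3]{For17}.

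\begin{lemma}\label{lem:0}
Let $K\subset \C^m$ be compact and convex.
\begin{enumerate}
\item Let $f$ be a map to $X$ which is holomorphic near $K$.
There are a convex open set $V\supset K$, a ball $B\subset \C^n$ about $0$ and a holomorphic map $\sigma:V\times B\to X$, such that $\sigma(z,0)=f(z)$ and $(z,w)\mapsto (z,\sigma(z,w))$ is an open embedding into $V\times X$.
We call $\sigma$ a chart along $f$.
\item Let $G_\nu$ be maps which are holomorphic near $K\times \cD_r^n$ and converge to $\sigma$ uniformly on this set.
For large $\nu$, there is a map $p_\nu$ to $\C^n$, holomorphic near $K$, with $G_\nu(z,p_\nu(z))=f(z)$.
Moreover, $p_\nu\to 0$ uniformly on $K$.
\item Let $Y\to Z$ be a holomorphic submersion of complex manifolds and let $F$ be a map to $Z$ which is holomorphic near $K\times \{0\}\subset \C^m\times \C^k$.
If $F(\cdot,0)$ lifts holomorphically to $Y$ near $K$, then $F$ lifts holomorphically to $Y$ near $K\times\{0\}$.
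\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f$ be holomorphic on a convex open set $V_0\supset K$.
Its graph has a Stein neighbourhood in $V_0\times X$ by \cite{Siu}, and $f^\ast T_X$ is trivial by Grauert's theorem.
By Cartan's Theorem B, a frame of $f^\ast T_X$ extends to holomorphic vector fields on this neighbourhood which are tangent to the fibres over $V_0$.
Define $\sigma(z,w)$ by applying their flows, with times $w_1,\dots ,w_n$, to the point $(z,f(z))$.
The claim holds for $V\Subset V_0$ and small $B$ by the inverse function theorem.

(2) After decreasing $r$, we may for large $\nu$ write $G_\nu(z,p)=\sigma(z,p+g_\nu(z,p))$, where $g_\nu$ is holomorphic near $K\times\cD_r^n$ and tends to zero uniformly on this set.
By the Cauchy estimates, $-g_\nu(z,\cdot)$ is a contraction of $\cD^n_{r/2}$ for large $\nu$ and all $z$ near $K$.
Its fixed point $p_\nu(z)$ has the required properties.

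(3) Let $F$ be defined on a product $U\times U'$ of convex open sets, and the given lift on $U$.
The fibre product $(U\times U')\times_ZY$ is a manifold with a submersion to $U\times U'$.
The graph of the lift is a Stein submanifold of it, and so has a Stein neighbourhood.
On this neighbourhood, the $k$ coordinate vector fields of $U'$ lift to holomorphic vector fields.
Applying their flows successively to the graph gives a section near $K\times\{0\}$.
\end{proof}

\begin{lemma}\label{lem:1}
Let $\chi$ be a smooth function on $\C$ with compact support.
There is a constant $C$ with the following property.
For all small $h>0$ there is a rational function
$$
\varphi(\zeta)=\sum_j\frac{a_j}{\zeta-c_j},\qquad 0<|a_j|\leq Ch^2,
$$
whose poles have mutual distance at least $h$ and lie within distance $h$ of the support of $\dbar \chi$, such that, with $\psi_j(\zeta):=\varphi(\zeta)-a_j/(\zeta-c_j)$,
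\begin{align}
|\varphi(\zeta)-\chi(\zeta)|&\leq Ch\log(1/h) &&\text{if $|\zeta-c_j|\geq h/4$ for all $j$,}\label{eq:phi}\\
|\psi_j(\zeta)-\chi(c_j)|&\leq Ch\log(1/h) &&\text{if $|\zeta-c_j|\leq h/2$.}\label{eq:psi}
\end{align}
\end{lemma}
\begin{proof}
Put $\mu:=\pi^{-1}\partial\chi/\partial\bar \zeta$.
The Cauchy--Pompeiu formula reads $\chi(\zeta)=\int \mu(c)(\zeta-c)^{-1}\,d\lambda(c)$, where $\lambda$ is the Lebesgue measure.
Divide $\C$ into a grid of squares $S_j$ of side $h$ with centres $c_j$, put $a_j:=\int_{S_j}\mu\,d\lambda$, and omit from $\varphi$ the terms with $a_j=0$.

Let $\zeta$ be as in (\ref{eq:phi}).
There are boundedly many squares with $|\zeta-c_j|<3h$, and each of them contributes $O(h)$ both to $\varphi(\zeta)$ and to the integral.
For $c$ in one of the other squares $S_j$, we have $|\zeta-c|\geq 2h$ and
$$
\left|\frac1{\zeta-c}-\frac1{\zeta-c_j}\right|\leq \frac{2h}{|\zeta-c|^2}.
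$$
Integrating against $|\mu|$ gives $O(h\log(1/h))$, which proves (\ref{eq:phi}).
It follows that (\ref{eq:psi}) holds on the circle $|\zeta-c_j|=h/2$, and hence on the disc by the maximum principle.
\end{proof}

\begin{lemma}\label{lem:2}
Let $\ell$ be a non-constant affine function on $\C^m$, and let $L\subset \C^m$ be a convex set such that $K:=L\cap\{|\ell|\leq 1\}$ is non-empty.
Assume that either
\begin{itemize}
\item[(a)] $L$ is compact, or
\item[(b)] $L=\C\times K'$ with $K'$ compact, and $\ell=z_1$.
\end{itemize}
Assume further that every non-empty slice $L\cap\{\ell=c\}$ is liftable as a subset of the hyperplane $\{\ell=c\}$.
Let $k\geq 0$ and let $f$ be a map to $X$ which is holomorphic near $K\times\{0\}\subset \C^m\times \C^k$.
Then there is $r>0$ such that $f$ is a uniform limit on $K\times \cD_r^k$ of maps which are holomorphic near $L\times \cD_r^k$ in case (a), and near $\CP^1\times K'\times \cD_r^k$ in case (b).
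\end{lemma}
\begin{proof}
We identify $K$ and $L$ with $K\times\{0\}$ and $L\times \{0\}$, denote points of $\C^{m+k}$ by $x$, and regard $\ell$ as a function of $x$.
After a translation (of $K'$ only, in case (b)), we may assume that $0\in K$.
Let $\sigma:V\times B\to X$ be a chart along $f$, with $K\subset V\subset \C^{m+k}$, and put
$$
H(x,s,w):=\sigma(sx,w)\qquad\text{for $s\in \C$, $sx\in V$ and $w\in B$.}
$$
Choose $\eta>0$ with $L\cap\{|\ell|\leq 1+3\eta\}\subset V$.
Let $\chi:\C\to[0,1]$ be smooth, equal to $1$ near $\{|\zeta|\leq 1+\eta\}$ and equal to $0$ near $\{|\zeta|\geq 1+2\eta\}$.
The support of $\dbar\chi$ lies in the interior of the annulus $A:=\{1+\eta\leq|\zeta|\leq 1+2\eta\}$.

\smallskip
\emph{Step 1. Rational curves along the slices.}
For $c\in A$ and $\rho>0$, let $N(c,\rho)$ be the set of all $(x,s,w)$ with
$$
\dist(x,L)<\rho,\qquad |\ell(x)-c|<\rho,\qquad |s-\chi(c)|<\rho,\qquad |w|<\rho .
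$$
We claim that there are $\rho>0$ and $C$ such that, for every $c\in A$, there are holomorphic maps
$$
b_c:N(c,\rho)\times \CP^1\longrightarrow X\qquad\text{and}\qquad E_c:N(c,\rho)\times\{|\tau|<\rho\}\longrightarrow \C^n
$$
which for $|\tau|<\rho$ satisfy
\begin{gather}
b_c(x,s,w,\tau)=H\bigl(x,s+\tau,w+E_c(x,s,w,\tau)\bigr),\label{eq:bubble}\\
|E_c|+|\partial_wE_c|\leq C|\tau|^2.\label{eq:error}
\end{gather}
It suffices to find such constants for each $c$ separately.
Indeed, $A$ is compact and $N(c',\rho/2)\subset N(c,\rho)$ for all $c'$ close to $c$.

Fix $c\in A$ and put $\Sigma:=L\cap\{\ell=c\}$.
As $\rho\to 0$, the closures of the sets $N(c,\rho)$ are compact and decrease to $\Sigma':=\Sigma\times\{\chi(c)\}\times\{0\}$.
We may thus assume that $\Sigma$ is non-empty.
The map $H$ is defined near $\Sigma'$, because $V$ is convex and contains $0$ and $\Sigma$.
Since $\Sigma$ is liftable, the map $z\mapsto H((z,0),\chi(c),0)$ lifts to $M$ on a neighbourhood of $\Sigma$ in $\{\ell=c\}\subset\C^m$.
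Precompose the curves of this family with $\tau\mapsto \tau^2$.
They remain very free, and their derivatives at $0$ now vanish.
We have therefore lifted, through the submersion $\jet:M\to T_X$, the restriction of the map
$$
(x,s,w,\delta)\longmapsto \bigl(H(x,s,w),\ \delta\cdot\partial_sH(x,s,w)\bigr)\in T_X
$$
to the affine subspace given by $x\in\C^m\times\{0\}$, $\ell(x)=c$, $s=\chi(c)$, $w=0$ and $\delta=0$.
By Lemma \ref{lem:0}(3), this map itself lifts to $M$ near $\Sigma'\times\{0\}$.
Fix a small $\delta\neq 0$ and reparametrize the curves by $\tau\mapsto\tau/\delta$.
This gives a map $b_c$, holomorphic near $\Sigma'\times \CP^1$, which agrees with $H(x,s+\tau,w)$ to first order along $\tau=0$.
Since $\sigma$ is a chart, (\ref{eq:bubble}) defines a holomorphic map $E_c$ near $\Sigma'\times\{0\}$, and $E_c$ is divisible by $\tau^2$.
This yields (\ref{eq:error}) for small $\rho$ and proves the claim.

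We may assume that $\rho$ is smaller than the radius of $B$.
Choose a convex open neighbourhood $D\subset\{\dist(x,L)<\rho\}$ of $L$, such that $D\cap\{|\ell|\leq 1+3\eta\}$ is relatively compact in $V$.
In case (a) we take $D$ strongly convex with smooth boundary, and in case (b) we take it of the form $\C\times D'$.
Choose $r>0$ with $L\times\cD_r^k\subset D$.
All data chosen so far remain fixed.
From now on, $C$ denotes constants which do not depend on the parameter $h$ below.

\smallskip
\emph{Step 2. A Cousin problem.}
Apply Lemma \ref{lem:1} to $\chi$, with $h$ so small that all $c_j$ lie in $A$, and number the poles by $j\geq 1$.
Then $D$ is covered by the open sets
$$
D_0:=\{x\in D\mid |\ell(x)-c_j|>h/4\text{ for all $j$}\}\ \ \text{and}\ \ D_j:=\{x\in D\mid |\ell(x)-c_j|<h/2\},
$$
and the $D_j$ with $j\geq 1$ are pairwise disjoint.
Let $\epsilon=(\epsilon_j)_{j\geq 1}$ be a collection of bounded holomorphic maps $\epsilon_j:D_0\cap D_j\to \C^n$.
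We claim that there is a collection $\Lambda(\epsilon)=(\alpha_j)_{j\geq 0}$ of holomorphic maps $\alpha_j:D_j\to\C^n$, depending linearly on $\epsilon$, such that
\begin{equation}\label{eq:cousin}
\alpha_0-\alpha_j=\epsilon_j\ \text{ on $D_0\cap D_j$}\qquad\text{and}\qquad \|\Lambda(\epsilon)\|\leq Ch^{-1}\|\epsilon\| .
\end{equation}
Here $\|\cdot\|$ is the maximum of the supremum norms.

Choose smooth functions $\theta_j:\C\to[0,1]$ with $|d\theta_j|\leq C/h$, which are equal to $1$ near $\{|\zeta-c_j|\leq h/4\}$ and have compact support in $\{|\zeta-c_j|<h/2\}$.
Extending by zero, we get smooth maps
$$
\beta_0:=\sum_{j\geq 1}(\theta_j\circ\ell)\,\epsilon_j\ \text{ on $D_0$}\qquad\text{and}\qquad \beta_j:=(\theta_j\circ\ell-1)\,\epsilon_j\ \text{ on $D_j$},
$$
with $\beta_0-\beta_j=\epsilon_j$.
The forms $\dbar\beta_j$ glue to a smooth $\dbar$-closed form $\omega$ on $D$ with $\|\omega\|\leq Ch^{-1}\|\epsilon\|$.
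There is a solution $u$ of $\dbar u=\omega$ which depends linearly on $\omega$ and satisfies $\|u\|\leq C\|\omega\|$.
In case (a), this is the uniform estimate for $\dbar$ on smoothly bounded strongly pseudoconvex domains, due to Grauert--Lieb and Henkin, see \cite{Ker}.
In case (b), we have $\omega=g\,d\bar z_1$, where $g$ is holomorphic in the variables of $D'$ and vanishes for $|z_1|\geq 1+3\eta$, and we take for $u$ the Cauchy transform of $g$ in $z_1$.
The maps $\alpha_j:=\beta_j-u$ then satisfy (\ref{eq:cousin}).

\smallskip
\emph{Step 3. Gluing.}
Consider the holomorphic maps $\tau_j:=a_j/(\ell-c_j):D_j\to\CP^1$.
On $D_0\cap D_j$ we have $|\tau_j|\leq Ch$ and $\psi_j\circ \ell+\tau_j=\varphi\circ\ell$.
Let $\mathcal B$ be the complete metric space of all collections $\alpha=(\alpha_j)_{j\geq0}$ of holomorphic maps $\alpha_j:D_j\to \C^n$ with $\|\alpha\|\leq\rho/2$.
For small $h$ and $j\geq 1$, (\ref{eq:psi}) shows that $(x,\psi_j(\ell(x)),\alpha_j(x))\in N(c_j,\rho)$ for all $x\in D_j$ and $\alpha\in\mathcal B$.
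We may thus define
$$
\epsilon_j(\alpha)(x):=E_{c_j}\bigl(x,\psi_j(\ell(x)),\alpha_j(x),\tau_j(x)\bigr)\qquad\text{for $x\in D_0\cap D_j$.}
$$
By (\ref{eq:error}), we have $\|\epsilon(\alpha)\|\leq Ch^2$ and $\|\epsilon(\alpha)-\epsilon(\alpha')\|\leq Ch^2\|\alpha-\alpha'\|$.
By (\ref{eq:cousin}), the map $\alpha\mapsto\Lambda(\epsilon(\alpha))$ is therefore a contraction of $\mathcal B$ for small $h$.
Its fixed point $\alpha$ satisfies $\|\alpha\|\leq Ch$ and $\alpha_0=\alpha_j+\epsilon_j(\alpha)$ on $D_0\cap D_j$.
Put
$$
G_h(x):=\begin{cases}
H\bigl(x,\varphi(\ell(x)),\alpha_0(x)\bigr) & \text{for $x\in D_0$,}\\
b_{c_j}\bigl(x,\psi_j(\ell(x)),\alpha_j(x),\tau_j(x)\bigr) & \text{for $x\in D_j$, $j\geq1$.}
\end{cases}
$$

We check that the first expression is defined.
The points $\chi(\ell(x))x$ with $x\in D$ lie in a fixed compact subset of $V$, by the choice of $D$ and the convexity of $V$.
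Moreover, $(\varphi-\chi)(\ell(x))\,x$ tends to zero uniformly on $D_0$ as $h\to0$, by (\ref{eq:phi}).
(In case (b), where $z_1$ is unbounded, we also use the maximum principle for the function $\zeta\varphi(\zeta)$, which is holomorphic on $\{|\zeta|\geq 1+3\eta\}\cup\{\infty\}$.)
Hence, for small $h$, the map $x\mapsto(\varphi(\ell(x))x,\alpha_0(x))$ sends $D_0$ into a fixed compact subset of $V\times B$.

By (\ref{eq:bubble}), the two expressions agree on $D_0\cap D_j$, and so $G_h:D\to X$ is holomorphic.
In case (b), the bounded map from the previous paragraph extends across $\{\infty\}\times D'$ by Riemann's extension theorem, and so $G_h$ extends to $\CP^1\times D'$.
Finally, $K\times\cD_r^k$ is contained in $D_0$ for small $h$.
On this set, $\varphi\circ \ell\to1$ and $\alpha_0\to0$ uniformly as $h\to0$, and hence $G_h\to f$ uniformly.
\end{proof}

\begin{remark}
It will be essential that $r$ does not depend on the quality of the approximation.
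By Lemma \ref{lem:0}(2), this lets us recover a given map exactly from an approximation of a chart along it.
\end{remark}

\begin{lemma}\label{lem:3}
Assume that every point of $X$ lies on a very free rational curve.
Then every polyhedron is liftable.
\end{lemma}
\begin{proof}
Let $K$ be a polyhedron of type $(m,e)$.
We argue by induction on $e$ and, for fixed $e$, by induction on $m$.
For $m=0$ the assertion is our assumption on $X$.
Let $m\geq1$, let $f$ be holomorphic near $K$, and let $\sigma$ be a chart along $f$.

Suppose first that $e=0$, so that $K=\cD_1\times K'$ with $K'=\cD_1^{m-1}$.
By induction, $K'$ is liftable.
Apply case (b) of Lemma \ref{lem:2}, with $k=2n$, to the map
$$
F(z,p,q):=\sigma(z,p+z_1q),\qquad z=(z_1,z'),\quad p,q\in\C^n.
$$
We get $r>0$ and maps $G_\nu$, holomorphic near $\CP^1\times K'\times\cD_r^{2n}$, which converge to $F$ uniformly on $K\times \cD_r^{2n}$.
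By Lemma \ref{lem:0}(2), there are maps $p_\nu$, holomorphic near $K$ and tending to zero uniformly on $K$, with $G_\nu(z,p_\nu(z),0)=f(z)$.
For large $\nu$ and $z$ near $K$, define
$$
\gamma_z:\CP^1\longrightarrow X,\qquad \gamma_z(\tau):=G_\nu(z_1+\tau,z',p_\nu(z),0).
$$
This is holomorphic in $(z,\tau)$, and $\gamma_z(0)=f(z)$.
As very freeness is an open condition, it remains to show that, for large $\nu$, the curves $\gamma_z$ with $z\in K$ are very free.

For $z'\in K'$, consider the map
$$
(p,q)\longmapsto \bigl(F(0,z',p,q),\ \partial_{z_1}F(0,z',p,q)\bigr)\in T_X.
$$
Its differential at the origin is block triangular, with both diagonal blocks equal to $\partial_w\sigma((0,z'),0)$, and so it is invertible.
By the Cauchy estimates and the compactness of $K'$, the corresponding map for $G_\nu$ has invertible differential at $(p_\nu(z),0)$, for all $z\in K$ and all large $\nu$.
Let $\gamma:=G_\nu(\cdot,z',p_\nu(z),0)$.
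The derivatives of $G_\nu$ with respect to $p$ and $q$ are global sections of $\gamma^\ast T_X$, and we have just shown that their first order jets at $0$ span.
Thus (\ref{eq:jet}) is surjective and $\gamma$ is very free.
The same then holds for its reparametrization $\gamma_z$.

Suppose now that $e>0$.
Put $\ell:=\ell_{m+e}$ and let $L$ be the polyhedron of type $(m,e-1)$ defined by the other $\ell_i$.
If $\ell$ is constant, then $K=L$ is liftable by induction.
Otherwise, each non-empty slice $L\cap\{\ell=c\}$ is a polyhedron of type $(m-1,e)$ in its hyperplane, and so it is liftable by induction on $m$.
Case (a) of Lemma \ref{lem:2}, applied to $\sigma$ with $k=n$, together with Lemma \ref{lem:0}(2), yields a map $G$, holomorphic near $L\times\cD_r^n$, and a map $p$ to $\cD_r^n$, holomorphic near $K$, such that
$$
f(z)=G(z,p(z)).
$$
The set $L\times \cD_r^n$ is a polyhedron of type $(m+n,e-1)$.
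By induction on $e$, the map $G$ lifts to $M$ near this set, and hence $f$ lifts to $M$ near $K$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}

Every point of a rationally connected complex projective manifold lies on a very free rational curve, see \cite[Theorem IV.3.9]{Kol}.
It is therefore enough to prove Theorem \ref{thm:general}.

Let $K\subset\C^m$ be compact and convex, and let $f:U\to X$ be holomorphic on an open set $U\supset K$.
For each $z\notin K$ there is an affine function $\ell$ with $|\ell|\leq 1$ on $K$ and $|\ell(z)|>1$.
Indeed, some linear function maps $z$ to a point outside the compact convex image of $K$, and this image lies in a closed disc which misses that point.
Intersecting a polydisc that contains $K$ with finitely many such sets $\{|\ell|\leq1\}$, we find a polyhedron $P$ with $K\subset P\subset U$.

By Lemma \ref{lem:3}, the hypothesis on the slices in Lemma \ref{lem:2} holds whenever $L$ is a polyhedron or the product of $\C$ with a polydisc.
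We apply that lemma with $k=0$.
By case (a), we can remove the inequalities $|\ell_i|\leq1$ with $i>m$ from the definition of $P$ one at a time.
Hence $f$ is a uniform limit on $P$ of maps which are holomorphic near a closed polydisc containing $P$.
By case (b), a map which is holomorphic near a closed polydisc is a uniform limit there of maps which are holomorphic near the polydisc obtained by increasing one of the radii arbitrarily.

Let $\varepsilon>0$ and let $P\subset P_1\subset P_2\subset\cdots$ be an exhaustion of $\C^m$ by sufficiently large closed polydiscs in the coordinates $\ell_1,\dots,\ell_m$.
Put $P_0:=P$ and $f_0:=f$.
By the previous paragraph, we find inductively maps $f_i$, holomorphic near $P_i$, such that $f_i$ has distance less than $2^{-i}\varepsilon$ from $f_{i-1}$ on $P_{i-1}$.
Since the metric on $X$ is complete, the $f_i$ converge locally uniformly to a holomorphic map $\C^m\to X$, which has distance at most $\varepsilon$ from $f$ on $K$.
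Thus $X$ is Oka. \qed

\begin{remark}
Theorem \ref{thm:general} also applies to the complement of a closed subvariety of codimension at least two in a rationally connected projective manifold.
Indeed, a general deformation of a very free curve through a given point of the complement avoids the subvariety, see \cite[Proposition II.3.7]{Kol}.
On the other hand, the number of inserted curves in Lemma \ref{lem:2} grows as $h\to 0$, and the entire maps above are obtained only as limits.
The argument therefore does not decide whether rationally connected varieties are unirational or algebraically elliptic.
\end{remark}

\end{document}
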